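\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[plainpages=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MS}{\mathcal{S}}
\newcommand{\pball}{\mathfrak{B}}
\newcommand{\ep}{\epsilon}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\title{The size of the singular sets of immersed mean-convex flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove that the first singular set of the mean curvature flow of a closed, immersed, mean-convex hypersurface in $\R^{n+1}$ has Hausdorff and packing dimension at most $n-1$. This bound is sharp. The main tool is an $\ep$-regularity theorem that holds at every multiplicity.
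\end{abstract}

\section{Introduction}

Let $M$ be a closed manifold of dimension $n\ge2$. A smooth family of immersions $F:M\times[0,T)\to\R^{n+1}$ is a mean curvature flow if
\begin{equation*}
\partial_tF=-H\nu,
\end{equation*}
where $\nu$ is a unit normal field and $H=\mathrm{div}\,\nu$. We write $M_t$ for the immersed hypersurface $F(\cdot,t)$, and we always take $T$ to be the maximal time of smooth existence. The flow is \emph{mean-convex} if $H\ge0$ on $M_0$.

A convex hypersurface contracts to a single point, by a theorem of Huisken \cite{Hui84}. A mean-convex hypersurface can become singular on a much larger set. For example, a thin ring $S^1\times S^{n-1}$ of revolution collapses onto a sphere of dimension $n-1$. It is a basic problem to decide how large the following set can be.

\begin{defn}
The \textbf{singular set} $\MS$ consists of all $x\in\R^{n+1}$ such that the second fundamental form $A$ is unbounded in $B(x,r)\times(T-r^2,T)$ for every $r\in(0,\sqrt T)$.
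\end{defn}

For \emph{embedded} mean-convex flows, White \cite{Whi00,Whi03} proved that $\dim\MS\le n-1$ and that all tangent flows at points of $\MS$ are round spheres or cylinders of multiplicity one. Haslhofer and Kleiner \cite{HK17} derived this theory from the noncollapsing estimate of Sheng--Wang \cite{SW09} and Andrews \cite{And12}. The dimension bound was refined by Cheeger--Haslhofer--Naber \cite{CHN13} and Colding--Minicozzi \cite{CM16}, and Fang and Li \cite{FL25} obtained sharp volume estimates in terms of the entropy and the noncollapsing constant. Finer descriptions of the singular set have recently been given in \cite{SWX25,DHS26,FHW26}. Multiplicity one is essential in all of these works.

For \emph{immersed} mean-convex flows, the convexity estimates of Huisken and Sinestrari \cite{HS99a,HS99b} still hold, but noncollapsing and multiplicity one fail. This is already visible for plane curves. A small loop contracts to a cusp, its tip is modeled on the grim reaper, and the tangent flow is a line of multiplicity two \cite{Ang91,AV95}. We call a singular point a \emph{fold} if one of its tangent flows is supported in a hyperplane. The stratification theorem \cite{Whi97} bounds the dimension of the set of folds only by $n$.

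The closest earlier result is due to Ecker \cite{Eck13}, who built on integral estimates of Head \cite{Hea13} and of Huisken and Sinestrari. He showed that $\dim\MS\le k-1$ for immersed $k$-convex flows with $k\le n-1$. In the mean-convex case $k=n$, his method gives $\mathscr H^n(\MS)=0$, and he left the dimension bound open. Our main theorem settles this case.

\begin{thm}\label{thm:main}
Let $\{M_t\}_{t\in[0,T)}$ be the mean curvature flow of a closed, immersed, mean-convex hypersurface in $\R^{n+1}$. For every $\ep>0$, the singular set $\MS$ is a countable union of sets $E$ whose $r$-neighborhoods satisfy
\begin{equation}\label{eq:main}
|B_r(E)|\le C_E\,r^{2-\ep}\qquad\text{for all }r\in(0,1).
\end{equation}
In particular, the Hausdorff dimension and the packing dimension of $\MS$ are at most $n-1$.
\end{thm}

Here $|\cdot|$ is Lebesgue measure on $\R^{n+1}$. The ring above shows that the bound $n-1$ is attained. We do not prove that $\mathscr H^{n-1}(\MS)$ is finite or that \eqref{eq:main} holds for $\MS$ itself, although both are known for embedded flows.

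Our second result takes the place of Brakke's regularity theorem. It makes no assumption on the density. In the statement, $\pball(X,r)$ is a parabolic ball, $\Lambda$ bounds the area ratios, $r_0$ is the scale defined in \eqref{eq:r0}, and $\alpha$ is the exterior noncollapsing constant from Proposition \ref{prop:ext}.

\begin{thm}[$\ep$-regularity]\label{thm:eps}
There exist constants $\ep_0>0$ and $C_1\ge1$, depending only on $n$, $\alpha$ and $\Lambda$, with the following property. Let $X=(x,t)$ and $r\le r_0$ satisfy $[t-r^2,t+r^2]\subset[3T/4,T)$. If
\begin{equation*}
r^{-n}\int_{t-r^2}^{t+r^2}\int_{M_s\cap B(x,r)}H^2\,d\mu_s\,ds\le\ep_0,
\end{equation*}
then $|A|\le C_1/r$ in $\pball(X,r/16)$.
\end{thm}

This gives a volume estimate with a uniform constant for the region of high curvature.

\begin{cor}\label{cor:vol}
Let $\mathcal A_r$ be the set of spacetime points of the flow at which $|A|\ge1/r$. If $r\le R\le r_0$ and $X=(x,t)$ with $t\ge7T/8$, then
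\begin{equation*}
\vol\big(\pball_r(\mathcal A_r)\cap\pball(X,R)\big)\le C(n,\alpha,\Lambda)\,r^3R^n.
\end{equation*}
\end{cor}

For noncollapsed flows, the corresponding power of $r$ in \cite{FL25} is four. The power three is the one seen on the product of a grim reaper with $\R^{n-1}$.

We also obtain the following description of the singularities, with no assumption on the blow-up rate.

\begin{thm}\label{thm:tangent}
Let $x\in\MS$. Every sequence of parabolic blow-ups at $(x,T)$ has a subsequence that converges smoothly, for negative times, to a properly immersed self-shrinker with $H\ge0$. If this shrinker lies in a hyperplane, then it covers the hyperplane with both orientations, and $x$ is a limit of self-intersection points of $M_t$ along a sequence of times tending to $T$.
\end{thm}

The proof of Theorem \ref{thm:main} has three parts.

First, one half of noncollapsing survives for immersions. Since $H>0$, the map $F$ makes $N=M\times(0,T)$ a flat $(n+1)$-manifold, in which the flow is embedded. We run the two-point argument of \cite{And12} in $N$ and obtain exterior balls of radius $\alpha/H$. An interior counterpart for Alexandrov immersed flows is due to Lambert and M\"ader-Baumdicker \cite{LM24}.

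Second, we prove Theorem \ref{thm:eps} by studying the distance $d$ to the moving hypersurface, measured in $N$. As in \cite{ESS92}, $d$ is a supersolution of the heat equation. The exterior balls force $d$ to be smooth wherever $\partial_td$ is small. It follows that a sup-convolution of $d$ in time is almost a subsolution, and the classical mean value inequality can be applied to the difference of the two functions. This argument replaces White's expanding hole and sheeting theorems \cite{Whi00}.

Third, we analyze the folds. A calibration inequality, similar to the relative entropy inequality of \cite{FHLS20}, shows that both orientations occur at a fold. We then normalize the heights of the sheets, and mean-convexity forces the limits to be caloric polynomials of degree at most two. A three-scale argument in the spirit of Simon \cite{Sim83} shows that the nearby singular points lie close to the set where these polynomials agree, which is contained in a quadric of dimension at most $n-1$.

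The paper is arranged as follows. Section 2 fixes the notation and recalls standard estimates. In Section 3, we prove exterior noncollapsing, Theorem \ref{thm:eps} and Corollary \ref{cor:vol}. Section 4 treats the folds and contains the proof of Theorem \ref{thm:tangent}. Theorem \ref{thm:main} is proved in Section 5.

\section{Preliminaries}

This section collects the standard facts that we use. None of them requires embeddedness.

\subsection{Notations and conventions}

We denote Euclidean balls by $B(x,r)$. For a spacetime point $X=(x,t)$, we set $\|X\|=\max\{|x|,|t|^{1/2}\}$ and $\pball(X,r)=B(x,r)\times(t-r^2,t+r^2)$. The parabolic $r$-neighborhood of a set is denoted by $\pball_r(\cdot)$, and $\vol$ is Lebesgue measure on spacetime.

Integrals over $M_t$ are taken on $M$ with respect to the induced measure $\mu_t$, so they count multiplicity. An estimate holds in a subset $U$ of spacetime if it holds at every $(p,t)$ with $(F(p,t),t)\in U$. The principal curvatures are $\lambda_1,\dots,\lambda_n$. The operators $\nabla$ and $\Delta$ act on $M_t$, while $D$ is the Euclidean derivative.

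\subsection{Mean-convex flows}

Along the flow we have
\begin{equation}\label{eq:evol}
(\partial_t-\Delta)F=0,\qquad(\partial_t-\Delta)\nu=|A|^2\nu,\qquad(\partial_t-\Delta)H=|A|^2H.
\end{equation}
By the strong maximum principle, $H>0$ for $t>0$. We therefore shift the initial time slightly and assume throughout that $h_0:=\min_{M_0}H>0$. Then $H\ge h_0$ for all times. The maximum principle also gives $|A|\le C_0H$ for a constant $C_0$; see \cite{HS99a}. We define
\begin{equation}\label{eq:r0}
r_0:=\min\{h_0T/8,\ \sqrt T/10\}.
\end{equation}

We need the following interior estimates of Ecker and Huisken \cite[Section 3]{EH91}, which are proved by the maximum principle on $M$.

\begin{prop}\label{prop:EH}
\begin{enumerate}[label=(\alph*)]
\item If $|A|\le K/r$ in $B(x,r)\times[t-r^2,t]$, then $|\nabla^mA|\le C(n,m,K)r^{-m-1}$ in $B(x,r/2)\times[t-r^2/4,t]$.
\item If $\la\nu,e\ra\ge1/2$ in $B(x,r)\times[T-r^2,T)$ for a fixed unit vector $e$, then $x\notin\MS$.
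\end{enumerate}
\end{prop}

\subsection{The monotonicity formula}

For $X=(x,t_0)$ and $t<t_0$, let
\begin{equation*}
\Phi_X(y,t)=(4\pi(t_0-t))^{-n/2}e^{-\frac{|y-x|^2}{4(t_0-t)}}.
\end{equation*}
The weighted form of Huisken's formula \cite{Hui90}, \cite[Chapter 4]{Eck04} reads
\begin{equation}\label{eq:mono}
\frac d{dt}\int_{M_t}f\,\Phi_X=\int_{M_t}\left[(\partial_t-\Delta)f-f\left(H-\frac{\la F-x,\nu\ra}{2(t_0-t)}\right)^2\right]\Phi_X.
\end{equation}
We record three consequences. First, there is a constant $\Lambda$ such that
\begin{equation}\label{eq:area}
\mu_t(M_t\cap B(x,r))\le\Lambda r^n\qquad\text{for all }x,\ r\text{ and }t.
\end{equation}
Second, if $f\ge0$ and $(\partial_t-\Delta)f\le0$, then
\begin{equation}\label{eq:mean}
f(p,t_0)\le\int_{M_t}f\,\Phi_{(F(p,t_0),t_0)}\qquad\text{for }t<t_0.
\end{equation}
Third, let $x=F(p,t_0)$ and apply \eqref{eq:mean} to $f=(2n\tau-|F-x|^2-2n(t-t_0))_+^3$. This gives
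\begin{equation}\label{eq:lower}
\mu_{t_0-\tau}\big(M_{t_0-\tau}\cap B(x,2\sqrt{n\tau})\big)\ge c(n)\tau^{n/2}.
\end{equation}

Finally, we set
\begin{equation*}
\Theta(x,r):=\int_{M_{T-r^2}}\Phi_{(x,T)}.
\end{equation*}
This quantity is nondecreasing in $r$, and we write $\Theta(x)$ for its limit as $r\to0$. By \eqref{eq:mean}, $\Theta(x,r)\ge1$ for every $x$ in the compact set $\MS$.

\section{Exterior noncollapsing and $\ep$-regularity}

In this section, we work in the manifold $N=M\times(0,T)$. Since $H>0$, the map $F:N\to\R^{n+1}$ is a local diffeomorphism. We give $N$ the flat pulled-back metric, with Laplacian $\Delta_N$. The time coordinate $u:N\to(0,T)$ is then an arrival time function, and
\begin{equation*}
Du=-\nu/H,\qquad 0<|Du|\le1/h_0.
\end{equation*}

A \emph{lift through $p$} of a closed Euclidean ball is a continuous right inverse of $F$ on that ball whose image contains $p$. Such a lift is unique and $1$-Lipschitz, and it extends to a slightly larger ball. We identify a lifted ball with its image in $N$. If the metric ball of radius $\rho$ about $q$ is relatively compact in $N$, then $\overline B(F(q),\rho)$ lifts through $q$, by means of the exponential map.

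\begin{prop}[Exterior noncollapsing]\label{prop:ext}
There is $\alpha\in(0,1]$ such that the following holds for every $p\in N$ with $u(p)\ge T/2$. The closed ball of radius $\alpha/H(p)$ centered at $F(p)+\alpha\nu(p)/H(p)$ lifts through $p$, and $u<u(p)$ on the lifted ball except at $p$.
\end{prop}

\begin{proof}
Let $k=e^uH/a$, where $a>0$ is small. Let $B_p$ be the closed ball of radius $1/k(p)$ centered at $F(p)+\nu(p)/k(p)$. Call $p$ \emph{good} if $B_p$ lifts through $p$ and $u<u(p)$ on the lift except at $p$. The level set $\{u=T/2\}$ is compact and embedded in $N$, so all its points are good when $a$ is small. We also require $a<1/C_0$, so that $k+\lambda_i>0$, and $2a/h_0^2\le T/4$, so that $u\ge T/4$ on all the lifts considered below. It suffices to prove that every point with $u\ge T/2$ is good.

Goodness is an open condition. Indeed, the strict inequality persists away from the point of tangency by continuity, and near that point because $k+\lambda_i>0$. Hence, if the assertion fails, there is a first time $t_*>T/2$ at which some point $p$ is not good. The lifts at earlier times take values in the compact set $M\times[T/4,t_*]$. Passing to the limit, we see that $B_{p'}$ lifts through $p'$ whenever $u(p')=t_*$, with $u\le t_*$ on the lift. Since $Du\ne0$, this inequality is strict in the interior. Thus there is a point $q\ne p$ on the boundary of the lift of $B_p$ with $u(q)=t_*$, and $M_{t_*}$ is tangent to $\partial B_p$ at $q$.

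For $p'$ near $p$ and $q'$ near $q$ on a common time slice, define
\begin{equation*}
Z=\frac{k(p')}2|V|^2-\la V,\nu(p')\ra,\qquad V=F(q')-F(p').
\end{equation*}
The lift of $B_p$ extends to a neighborhood, and this extension contains $q'$ and the lift of $B_{p'}$. So $Z<0$ would place $q'$ in the interior of the lift of $B_{p'}$. Therefore $Z\ge0$ for $t\le t_*$, while $Z=0$ at $(p,q)$.

We now compute at $(p,q)$, following \cite{And12}. Let $w=V/|V|$. Choose normal coordinates at $p$ along principal directions $e_i$, and at $q$ along the vectors $e_i-2\la e_i,w\ra w$, which are tangent to $\partial B_p$ there. The condition $\partial_{p_i}Z=0$ gives
\begin{equation*}
\nabla_ik=2(k+\lambda_i)\la w,e_i\ra/|V|.
\end{equation*}
Hence
\begin{equation*}
\partial_{p_i}\partial_{q_i}Z=-\nabla_ik\,\la V,e_i\ra-(k+\lambda_i)(1-2\la w,e_i\ra^2)=-(k+\lambda_i).
\end{equation*}
From \eqref{eq:evol} and $(\partial_t-\Delta)k=(|A|^2+1)k$, we get
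\begin{equation*}
(\partial_t-\Delta_p-\Delta_q)Z=|A|^2Z+\frac k2|V|^2+2\la\nabla k,V\ra-2nk-2H.
\end{equation*}
Combining these identities yields
\begin{equation*}
\partial_tZ-\sum_i(\partial_{p_i}+\partial_{q_i})^2Z=\frac k2|V|^2+4\sum_i(k+\lambda_i)\la w,e_i\ra^2>0.
\end{equation*}
This is impossible at a minimum of $Z$ over $t\le t_*$.
\end{proof}

In particular, for $t\ge T/2$ we have $\lambda_i\ge-H/\alpha$, and hence
\begin{equation}\label{eq:pinch}
|A|\le C(n,\alpha)H.
\end{equation}

Next, we introduce the distance function
\begin{equation*}
d(q,t):=\dist_N(q,\{u\ge t\}).
\end{equation*}
It is $1$-Lipschitz in $q$, and it is nondecreasing and locally Lipschitz in $t$. Suppose that $t\in[3T/4,T)$ and $0<d(q,t)<2r_0$. Then $T/4\le u\le t$ within distance $d(q,t)$ of $q$, so $\overline B(F(q),d(q,t))$ lifts through $q$. The lifted ball meets $\{u=t\}$ in a nonempty set of boundary points, which we call the \emph{feet} of $(q,t)$. Each foot $p$ satisfies $F(q)=F(p)+d(q,t)\nu(p)$.

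\begin{lem}\label{lem:dist}
Suppose that $t\in(3T/4,T)$ and $0<d(q,t)<2r_0$.
\begin{enumerate}[label=(\alph*)]
\item If a smooth function $\varphi$ touches $d$ from below at $(q,t)$, then $(\partial_t-\Delta_N)\varphi\ge0$ there.
\item Suppose that $\kappa\,d(q,t)\le\alpha/2$ and
\begin{equation*}
\liminf_{s\downarrow0}\frac{d(q,t+s)-d(q,t)}s\le\kappa.
\end{equation*}
Then $(q,t)$ has a unique foot $p$, and $d$ is smooth near $(q,t)$. At this point,
\begin{equation*}
\partial_td=H(p)\le\kappa\qquad\text{and}\qquad(\partial_t-\Delta_N)d\le C(n,\alpha)\kappa^2d.
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $p$ be a foot. For $q'$ near $q$ and $p'$ near $p$, we have
\begin{equation*}
\varphi(q',u(p'))\le d(q',u(p'))\le|F(q')-F(p')|,
\end{equation*}
with equality at $(q,p)$. Moving $p'$ along its flow line gives $\partial_t\varphi=H(p)$. Moving $q'$ along $\nu$ gives $D^2\varphi(\nu,\nu)\le0$. Now move $q'$ by $se_i$, and move $p'$ a distance $s$ along the geodesic of $M_t$ in the principal direction $e_i$. The right side becomes $d+\lambda_is^2/2+O(s^3)$, so $D^2\varphi(e_i,e_i)\le\lambda_i$. Summing over $i$ proves (a).

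(b) Choose a sequence $s\downarrow0$ that realizes the lower limit, and let $p_s$ be a foot of $(q,t+s)$. A subsequence of $p_s$ converges to a foot $p$ of $(q,t)$. Following the flow line of $p_s$ backwards for time $s$, we find
\begin{equation*}
d(q,t)\le d(q,t+s)-sH(p_s)+O(s^2).
\end{equation*}
Thus $H(p)\le\kappa$. The ball of Proposition \ref{prop:ext} at $p$ then has radius at least $2d(q,t)$, so it contains the lifted ball about $q$. Hence $p$ is the only foot, and $1+d\lambda_i\ge1/2$. Feet of nearby points are close to $p$, so $d$ is smooth near $(q,t)$ by the inverse function theorem. Finally, $\partial_td=H(p)$ and
\begin{equation*}
\Delta_Nd=\sum_i\frac{\lambda_i}{1+d\lambda_i}\ge H-2d|A|^2.
\end{equation*}
The conclusion follows from \eqref{eq:pinch}.
\end{proof}

The following scale-invariant quantity measures how far the flow moves, as seen from $N$.

\begin{defn}
Let $X=(x,t)$ and $r\le r_0$ satisfy $[t-r^2,t+r^2]\subset[3T/4,T)$. The \textbf{displacement} at $X$ and scale $r$ is
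\begin{equation*}
\omega(X,r):=\frac1r\sup\big\{d(q,t+r^2)-d(q,t-r^2)\ \big|\ F(q)\in B(x,r),\ d(q,t-r^2)\le r\big\}.
\end{equation*}
\end{defn}

Note that $r\,\omega(X,r)$ is nondecreasing in $r$. The key point is that small displacement passes to smaller scales.

\begin{prop}\label{prop:decay}
There are $\theta,\delta_0\in(0,1/8)$, depending only on $n$ and $\alpha$, such that $\omega(X,r)\le\delta$ implies $\omega(X,\theta r)\le\delta$ for every $\delta\in(0,\delta_0]$.
\end{prop}

\begin{proof}
By translating and rescaling, we assume that $X=(0,0)$ and $r=1$. Set $\kappa=\delta/\theta^2$, and take $\delta_0$ so small that $\kappa\le\alpha/2$. Let $q$ satisfy $|F(q)|<\theta$ and $d(q,-\theta^2)\le\theta$. We must show that
\begin{equation}\label{eq:goal}
d(q,\theta^2)-d(q,-\theta^2)\le\theta\delta.
\end{equation}
We may assume that $d(q,\theta^2)>0$.

\textbf{Step 1}: We replace $q$ by a point far from the hypersurface. On $[-1,1]$, the function $d(q,\cdot)$ increases by at most $\delta$ and is bounded by $1/4$. Hence $\partial_td(q,s)\le\kappa$ at some $s\in(\theta^2,2\theta^2)$. By Lemma \ref{lem:dist}(b), the foot $p$ of $(q,s)$ satisfies $\alpha/H(p)\ge2$. Let $q'$ be the point at distance $1/2$ from $p$ on the normal ray through $q$. Proposition \ref{prop:ext} gives $d(q',s)=1/2$. Since $\dist_N(q,q')=1/2-d(q,s)$, the triangle inequality yields
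\begin{equation}\label{eq:raise}
d(q,\theta^2)-d(q,-\theta^2)\le d(q,s)-d(q,-\theta^2)\le d(q',s)-d(q',-\theta^2).
\end{equation}
Let $B$ be the lifted open ball of radius $1/4$ about $q'$. On $B$ we have $|F|<1$ and $1/4\le d(\cdot,s)\le3/4$. Our hypothesis therefore gives
\begin{equation}\label{eq:osc}
d(\cdot,1)-d(\cdot,-1)\le\delta\ \text{ on }B,\qquad 1/8\le d\le1\ \text{ on }B\times[-1,1].
\end{equation}

\textbf{Step 2}: We construct an approximate subsolution. On $B\times(-1,3/4)$, define
\begin{equation*}
d^*(y,t):=\max_{t\le t'\le1}\big(d(y,t')-\kappa(t'-t)\big).
\end{equation*}
By \eqref{eq:osc}, every maximizer satisfies $t'-t\le\delta/\kappa=\theta^2$. Hence
\begin{equation}\label{eq:sandwich}
d(y,t)\le d^*(y,t)\le d(y,t+\theta^2).
\end{equation}
Suppose that a smooth function $\varphi$ touches $d^*$ from above at $(y,t)$, and let $t'$ be a maximizer. Since $d^*-\kappa t$ is nonincreasing in $t$, we have $\partial_t\varphi(y,t)\le\kappa$. Moreover, the function
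\begin{equation*}
(z,\tau)\longmapsto\varphi(z,\tau-t'+t)+\kappa(t'-t)
\end{equation*}
touches $d$ from above at $(y,t')$. Lemma \ref{lem:dist}(b) thus applies at $(y,t')$ and gives $(\partial_t-\Delta_N)\varphi\le C\kappa^2$ at $(y,t)$.

Together with Lemma \ref{lem:dist}(a), this shows that
\begin{equation*}
(\partial_t-\Delta_N)d^*\le C\kappa^2\qquad\text{and}\qquad(\partial_t-\Delta_N)d\ge0
\end{equation*}
in the viscosity sense. For the heat operator, such inequalities also hold in the sense of distributions \cite{Ish95}.

\textbf{Step 3}: On $B\times(-1/2,1/2)$, consider
\begin{equation*}
\psi(y,t):=d^*(y,t+2\theta^2)-d(y,t-\theta^2)\ge0.
\end{equation*}
Then $(\partial_t-\Delta_N)\psi\le C\kappa^2$. By \eqref{eq:osc} and \eqref{eq:sandwich},
\begin{equation*}
\int_{-1/2}^{1/2}\psi(y,t)\,dt\le\int_{-1/2}^{1/2}\big(d(y,t+3\theta^2)-d(y,t-\theta^2)\big)\,dt\le4\theta^2\delta.
\end{equation*}
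The mean value inequality on the Euclidean ball $B$ now gives
\begin{equation*}
\psi(q',0)\le C(n,\alpha)\big(\theta^2\delta+\delta^2\theta^{-4}\big).
\end{equation*}
The right side of \eqref{eq:raise} is at most $\psi(q',0)$. Choosing first $\theta$ and then $\delta_0$ small, we obtain \eqref{eq:goal}.
\end{proof}

We can now prove the main result of this section.

\begin{proof}[Proof of Theorem \ref{thm:eps}]
We rescale so that $r=8$, and we let $\mathcal E\le8^n\ep_0$ be the integral of $H^2$ over $\pball(X,8)$. Let $\delta=\delta(n,\alpha)\le\delta_0$ be a constant to be chosen in Step 2.

\textbf{Step 1}: We show that if $\ep_0$ is small, then $\omega(X',1)\le\delta$ for every $X'=(x',t')$ with $\|X'-X\|\le1$. Otherwise there is $q$ with $F(q)\in B(x',1)$, $d(q,t'-1)\le1$ and
\begin{equation*}
d(q,t'+1)>d(q,t'-1)+\delta.
\end{equation*}
Let $p$ be a point of $\{u\ge t'-1\}$ nearest to $q$. Then $|F(p)-x|\le3$ and $d(p,t'+1)>\delta$. So the ball of radius $\delta$ about $F(p)$ has a lift $B$ through $p$ that is contained in $\{u<t'+1\}$.

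Let $\tau=\delta^2/(16n)$. For times in $[u(p)-\tau,u(p)]$, the function used to prove \eqref{eq:lower} is supported in $\overline B(F(p),\delta/2)$. It remains a subsolution if we set it equal to zero outside $B$. Hence the part of $\{u=u(p)-\tau\}$ in the concentric ball $\frac12B$ has area at least $c(n)\delta^n$. Take a cutoff $0\le\phi\le1$ supported in $B$, with $\phi=1$ on $\frac12B$ and $|D\phi|\le4/\delta$. Since $\phi$ vanishes on $\{u=t'+1\}$,
\begin{equation*}
c(n)\delta^n\le\int_{u(p)-\tau}^{t'+1}\int_{M_s}\big(H^2\phi+H|D\phi|\big)\le\mathcal E+C\delta^{-1}(\Lambda\delta^n\mathcal E)^{1/2}.
\end{equation*}
This is false when $\ep_0$ is small. Iterating Proposition \ref{prop:decay}, we conclude that
\begin{equation}\label{eq:allscales}
\omega(X',\rho)\le\delta/\theta\qquad\text{whenever }\|X'-X\|\le1\text{ and }\rho\le1.
\end{equation}

\textbf{Step 2}: Among the points $p\in N$ for which $X'=(F(p),u(p))$ satisfies $\|X'-X\|\le1$, choose one that maximizes $H(p)(1-\|X'-X\|)$. Suppose that the maximum is at least $2$, and set $K=H(p)$. Then $H\le2K$ in $\pball(X',1/K)$. By \eqref{eq:pinch} and Proposition \ref{prop:EH}(a), we have $|\nabla H|\le CK^2$ and $|\partial_tH|\le CK^3$ in $\pball(X',1/(2K))$.

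In $N$ we have $|DH|\le|\nabla H|+|\partial_tH|/H$ and $|Du|=1/H$. A continuity argument along paths starting at $p$ gives $c=c(n,\alpha)\in(0,1)$ such that $H\ge K/2$ within distance $c/K$ of $p$. So $|Du|\le2/K$ there. For $\rho=\sqrt c/K$, it follows that $d(p,u(p)+\rho^2)\ge c/(2K)$. Since $d(p,u(p)-\rho^2)=0$, we get $\omega(X',\rho)\ge\sqrt c/2$. This contradicts \eqref{eq:allscales} if $\delta<\theta\sqrt c/2$.

Therefore $H\le4$ in $\pball(X,1/2)$, and \eqref{eq:pinch} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
Set $\rho=2C_1r$. We may assume that $\rho\le R/10$. Choose a maximal $4\rho$-separated subset of $\mathcal A_r\cap\pball(X,2R)$. It suffices to show that it has at most $C(R/\rho)^n$ points $X'=(x',t')$.

If $t'+\rho^2<T$, then Theorem \ref{thm:eps} shows that the integral of $H^2$ over $\pball(X',\rho)$ exceeds $\ep_0\rho^n$. These balls are disjoint. The integral of $H^2$ over $\pball(X,3R)$ is at most $CR^n$, by \eqref{eq:area} and the inequality $\frac d{dt}\int\phi^2\le-\frac12\int H^2\phi^2+2\int|D\phi|^2$ for a spatial cutoff $\phi$. So there are at most $C(R/\rho)^n$ such points.

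The remaining points are $4\rho$-separated in space. By \eqref{eq:lower}, $M_{T-2\rho^2}$ has area at least $c\rho^n$ in each ball $B(x',3\sqrt n\rho)$. These balls have bounded overlap, so \eqref{eq:area} gives the same bound.
\end{proof}

\section{Structure of folds}

In this section, we study blow-ups at singular points. We denote by $\MM_{x,r}$ the rescaled flow $r^{-1}(F(\cdot,T+r^2t)-x)$.

\begin{defn}
A \textbf{blow-up sequence} is a sequence $(x_j,r_j)$ with $x_j\in\MS$ and $r_j\to0$ such that
\begin{equation*}
\Theta(x_j,Kr_j)-\Theta(x_j,r_j/K)\to0\qquad\text{for every }K\ge1.
\end{equation*}
\end{defn}

The last condition is automatic when $x_j$ does not depend on $j$.

\begin{prop}\label{prop:smooth}
Let $(x_j,r_j)$ be a blow-up sequence. A subsequence of $\MM_{x_j,r_j}$ converges smoothly as immersions, on compact subsets of $\R^{n+1}\times(-\infty,0)$, to a flow $\sqrt{-t}\,\Sigma$. Here $\Sigma$ is nonempty and properly immersed, and it satisfies $H=\la F,\nu\ra/2\ge0$.
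\end{prop}

\begin{proof}
By \eqref{eq:mono}, the function $H-\la F,\nu\ra/(2|t|)$ on the rescaled flows tends to zero in $L^2$ on compact subsets of $\R^{n+1}\times(-\infty,0)$. For $X$ in such a subset and $\rho$ small and fixed, \eqref{eq:area} gives
\begin{equation*}
\rho^{-n}\iint_{\pball(X,\rho)}H^2\le C\rho^2+o(1).
\end{equation*}
Theorem \ref{thm:eps} and Proposition \ref{prop:EH}(a) then bound $A$ and all its derivatives locally uniformly. With \eqref{eq:area}, this gives smooth subsequential convergence. The limit is self-similar, and it is nonempty because $\Theta(x_j,r_j)\ge1$.
\end{proof}

A convergent blow-up sequence is called \emph{flat} if $\Sigma$ lies in a hyperplane. By the shrinker equation, this hyperplane is $e^\perp$ for a unit vector $e$. In that case $\Sigma$ consists of a finite number $Q$ of copies of $e^\perp$. On compact sets, the rescaled flows consist of $Q$ graphs over $e^\perp$, which we call \emph{sheets}. On each sheet, $\nu$ converges to $e$ or to $-e$.

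\begin{prop}\label{prop:orient}
In every flat blow-up sequence, both $e$ and $-e$ occur.
\end{prop}

\begin{proof}
Suppose that only $e$ occurs. We work with $\MM_{x_j,r_j}$ for $j$ large, and we set
\begin{equation*}
f=1-\la\nu,e\ra=\tfrac12|\nu-e|^2.
\end{equation*}

\begin{claim}\label{claim:tilt}
There are $\delta_1,\rho_1\in(0,1/2)$, depending only on $n$, $\alpha$ and $\Lambda$, with the following property. If $\rho\le\rho_1$ and $f\le\delta\le\delta_1$ in $B(y,2\sqrt\rho)\times[-4\rho^2,-\rho^2]$, then $f\le\delta+2n\rho$ in $\{y\}\times[-\rho^2,-\rho^2/4]$.
\end{claim}

\emph{Proof of Claim \ref{claim:tilt}}: For $z\in B(y,\frac32\sqrt\rho)$, let $\phi=\exp(-\sqrt{1+|F-z|^2/\rho^2})$, so that $|D\phi|\le\phi/\rho$. Using $\partial_t\nu=\nabla H$ and integrating by parts, we have $\frac d{dt}\int\la\nu,e\ra\phi=-\int H\la e,D\phi\ra$. Therefore
\begin{equation*}
\frac d{dt}\int_{M_t}f\phi=-\int_{M_t}\big(H^2\phi+H\la\nu-e,D\phi\ra\big)\le-\frac12\int_{M_t}H^2\phi+\rho^{-2}\int_{M_t}f\phi.
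\end{equation*}
At $t=-4\rho^2$, the hypothesis, \eqref{eq:area} and the exponential decay of $\phi$ give $\int f\phi\le C(\delta+\rho)\rho^n$. By Gronwall's inequality,
\begin{equation}\label{eq:calib}
\sup_{-4\rho^2\le t<0}\int_{M_t}f\phi+\int_{-4\rho^2}^0\int_{M_t}H^2\phi\le C(\delta+\rho)\rho^n.
\end{equation}
If $\delta_1$ and $\rho_1$ are small, Theorem \ref{thm:eps} at scale $\rho/4$ shows that $|A|\le C/\rho$ in $B(y,\frac32\sqrt\rho)\times[-\rho^2,-\rho^2/4]$.

It follows that $f\le1$ in $U=\overline B(y,\sqrt\rho)\times[-\rho^2,-\rho^2/4]$. Otherwise $f\ge1/2$ would hold on an intrinsic ball of area at least $c\rho^n$, contrary to \eqref{eq:calib}. Thus $(\partial_t-\Delta)f=-|A|^2\la\nu,e\ra\le0$ in $U$. The function
\begin{equation*}
\delta+\rho^{-1}\big(|F-y|^2+2n(t+\rho^2)\big)
\end{equation*}
solves the heat equation along the flow and dominates $f$ on the parabolic boundary of $U$. The claim follows from the maximum principle.

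Now choose $\rho\le\rho_1$ so small that $4n\rho\le\delta_1/2$ and $\sum_{m\ge0}2\sqrt{2^{-m}\rho}\le1$. For $j$ large, $f\le\delta_1/2$ in $B(0,2)\times[-1,-\rho^2]$. Applying the claim successively at the scales $2^{-m}\rho$, we obtain $f\le\delta_1$ in $B(0,1)\times[-1,0)$. By Proposition \ref{prop:EH}(b), $x_j\notin\MS$, which is a contradiction.
\end{proof}

Next, we measure the distance of the flow from a hyperplane. For $x\in\MS$, $\xi\in\R^{n+1}$ and $r\le\sqrt T$, define
\begin{equation*}
I_\xi(x,r):=\left(\int_{M_{T-r^2}}\la F-x,\xi\ra^2\,\Phi_{(x,T)}\right)^{1/2},\qquad I(x,r):=\min_{|\xi|=1}I_\xi(x,r).
\end{equation*}
The quantity $I_\xi$ is a norm in $\xi$, since a closed hypersurface does not lie in a hyperplane. It is nondecreasing in $r$ by \eqref{eq:mono}, and $I_\xi(x,r)\le C|\xi|r$ by \eqref{eq:area}. Moreover,
\begin{equation}\label{eq:sup}
|\la F-x,\xi\ra|\le CI_\xi(x,r)\qquad\text{in }B(x,r/2)\times[T-r^2/4,T).
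\end{equation}
To see this, let $X'$ be a point of the flow in this region. Apply \eqref{eq:mean} to smooth convex approximations of $|\la F-x,\xi\ra|$, and use the Cauchy--Schwarz inequality with $\int_{M_{T-r^2}}\Phi_{X'}^2/\Phi_{(x,T)}\le C$.

\begin{lem}\label{lem:lower}
For every $x\in\MS$, we have $\liminf_{r\to0}r^{-2}I(x,r)>0$.
\end{lem}

\begin{proof}
Suppose that $r_j^{-2}I(x,r_j)\to0$, and let $e_j$ attain the minimum in $I(x,r_j)$. A subsequence of $(x,r_j)$ is flat, with $e_j\to e$. Consider the point where one sheet meets the line $x+\R e_j$. It moves monotonically with speed at least $h_0$. Between the times $T-r_j^2/4$ and $T-r_j^2/8$, it therefore travels at least $h_0r_j^2/8$. This contradicts \eqref{eq:sup}.
\end{proof}

\begin{defn}
A scale $r\le\sqrt T$ is \textbf{controlled} at $x\in\MS$ if $I(x,2^mr)\le8^mI(x,r)$ for all integers $m\ge0$ with $2^mr\le\sqrt T$.
\end{defn}

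At controlled scales we can linearize the flow. Below, a \emph{caloric quadratic} is a function of the form $P(y)+t\Delta P$, where $P$ is a polynomial of degree at most two on $\R^n$.

\begin{prop}[Linearization]\label{prop:linear}
Let $(x_j,r_j)$ be a flat blow-up sequence such that $r_j$ is controlled at $x_j$, and identify $e^\perp$ with $\R^n$. After passing to a subsequence, there are caloric quadratics $v_1,\dots,v_Q$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $v_1=\dots=v_Q$, then $D^2v_i=0$ for all $i$.
\item Suppose that $y_j\in\MS$ and $(y_j-x_j)/r_j\to y$. Then $y\in\R^n$. Along a further subsequence, there is $c\in\R$ such that for every $s\in(0,1]$,
\begin{equation}\label{eq:expand}
\frac{I(y_j,sr_j)^2}{I(x_j,r_j)^2}\to\sum_i(v_i(y,0)-c)^2+2s^2\min_{b\in\R^n}\sum_i|Dv_i(y,0)-b|^2+2s^4\sum_i|D^2v_i|^2.
\end{equation}
\end{enumerate}
\end{prop}

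\begin{proof}
Let $\beta_j=I(x_j,r_j)/r_j$, and let $e_j$ attain the minimum in $I(x_j,r_j)$. Flatness gives $\beta_j\to0$ and, up to sign, $e_j\to e$. We work with $\MM_{x_j,r_j}$. After applying rotations that converge to the identity, we may assume that $e_j=e$. We write $I_\xi(K)$ for the rescaled quantity at the origin and scale $K$.

\textbf{Step 1}: We claim that, with $C$ independent of $j$,
\begin{equation}\label{eq:growth}
|\la F,e\ra|\le C\beta_j\big(1+\|(F,t)\|\big)^4
\end{equation}
on the whole rescaled flow. Let $K=2^m$ with $Kr_j\le\sqrt T$. Let $\xi$ be a minimizer at scale $K$ with $\la\xi,e\ra\ge0$, and let $\xi'$ be its projection to $\R^n$. Since the flows converge to $\R^n$,
\begin{equation}\label{eq:rotate}
C^{-1}|\xi'|\le I_{\xi'}(1)\le I_\xi(1)+I_e(1)\le(K^3+1)\beta_j.
\end{equation}
Hence $|\xi-e|\le CK^3\beta_j$, and
\begin{equation*}
I_e(K)\le I_\xi(K)+CK|\xi-e|\le CK^4\beta_j.
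\end{equation*}
By \eqref{eq:sup}, this proves \eqref{eq:growth} where $\|(F,t)\|\le\sqrt T/(4r_j)$. For the remaining points, note that $I(\cdot,\sqrt T/2)$ has a positive minimum on $\MS$. As $r_j$ is controlled, it follows that $\beta_j\ge C^{-1}r_j^2$. Then \eqref{eq:growth} follows from $|\la F,e\ra|\le|F|$.

\textbf{Step 2}: Let $w_{j,1},\dots,w_{j,Q}$ be the graph functions of the sheets. They solve linear parabolic equations whose coefficients converge smoothly to those of the heat equation. By \eqref{eq:growth}, a subsequence of $w_{j,i}/\beta_j$ converges smoothly on compact sets to a solution $v_i$ of the heat equation on $\R^n\times(-\infty,0)$. It has polynomial growth, so it is a polynomial.

Since $H>0$, we have $\partial_tv_i\le0$ if $\nu\to e$ on the $i$-th sheet, and $\partial_tv_i\ge0$ if $\nu\to-e$. A caloric polynomial with a sign on $\{t<0\}$ is constant. Indeed, its leading parabolically homogeneous part has the same sign, and this part has Gaussian mean zero if its degree is positive. So each $\partial_tv_i$ is constant. From \eqref{eq:pinch}, we also get
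\begin{equation*}
|D^2v_i|\le C|\partial_tv_i|.
\end{equation*}
Thus $v_i$ is a caloric quadratic. If all $v_i$ coincide, then $\partial_tv_i=0$ by Proposition \ref{prop:orient}, and (a) follows.

\textbf{Step 3}: Let $\hat y_j$ be the image of $y_j$ in the rescaled picture. It is a limit of points of the flow as $t\to0$, so \eqref{eq:growth} gives $|\la\hat y_j,e\ra|\le C\beta_j$. Hence $y\in\R^n$, and we may assume that $\la\hat y_j,e\ra/\beta_j\to c$.

Fix $s\in(0,1]$. By Step 2, \eqref{eq:growth} and \eqref{eq:area}, we have
\begin{equation*}
\beta_j^{-2}I_{e-\beta_jb}(\hat y_j,s)^2\to\sum_i\int_{\R^n}\big(v_i(y+z,-s^2)-c-\la b,z\ra\big)^2\,\frac{e^{-|z|^2/(4s^2)}}{(4\pi s^2)^{n/2}}\,dz,
\end{equation*}
locally uniformly in $b\in\R^n$. As in \eqref{eq:rotate}, a unit vector minimizing $I_\xi(\hat y_j,s)$ has projection $O(\beta_j)$ to $\R^n$. It is therefore of the form $\pm(1+o(1))(e-\beta_jb_j)$ with $b_j$ bounded. So the left side of \eqref{eq:expand} converges to the minimum over $b$ of the last expression. Finally,
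\begin{equation*}
v_i(y+z,-s^2)=v_i(y,0)+\la Dv_i(y,0),z\ra+\big(\tfrac12D^2v_i(z,z)-s^2\Delta v_i\big).
\end{equation*}
The three terms are orthogonal for the Gaussian measure, and computing their norms gives \eqref{eq:expand}.
\end{proof}

For a convergent blow-up sequence that is not flat, $I(x_j,sr_j)/r_j$ converges to a fixed positive multiple of $s$. We combine this with the case $y_j=x_j$ of \eqref{eq:expand}. It follows that every blow-up sequence with controlled scales has a subsequence along which
\begin{equation}\label{eq:three}
\frac{I(x_j,sr_j)^2}{I(x_j,r_j)^2}\to b_0+b_1s^2+b_2s^4,\qquad b_i\ge0,\quad b_0+b_1+b_2=1.
\end{equation}
This allows us to bound the decay rate of $I$ from both sides. We call $r$ \emph{dyadic} if it is an integer power of $2$.

\begin{prop}\label{prop:freq}
For every $x\in\MS$, there is $r(x)>0$ such that each dyadic $r\le r(x)$ is controlled at $x$ and satisfies
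\begin{equation}\label{eq:half}
I(x,r/2)^2\le\tfrac12I(x,r)^2.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:lower}, $r^{-3}I(x,r)\to\infty$. So there are arbitrarily small dyadic scales at which this quantity exceeds its values at all larger dyadic scales. These scales are controlled. By \eqref{eq:three}, every sufficiently small controlled scale satisfies $I(x,r)\le5I(x,r/2)$, and then $r/2$ is also controlled. Hence all sufficiently small dyadic scales are controlled.

Next, we claim that if \eqref{eq:half} fails at a sufficiently small dyadic $r$, then it also fails at $r/2$. Otherwise we obtain a limit \eqref{eq:three} with
\begin{equation*}
b_0+\frac{b_1}4+\frac{b_2}{16}\ge\frac12(b_0+b_1+b_2),\qquad b_0+\frac{b_1}{16}+\frac{b_2}{256}\le\frac12\Big(b_0+\frac{b_1}4+\frac{b_2}{16}\Big).
\end{equation*}
These inequalities say that $\frac12b_1+\frac78b_2\le b_0\le\frac18b_1+\frac7{128}b_2$. This forces $b_0=b_1=b_2=0$, which is impossible.

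Thus a single failure at a small scale would give $I(x,r)^2\ge cr$ for all smaller dyadic $r$. This contradicts $I(x,r)\le Cr$.
\end{proof}

We can now locate the singular points near a fold.

\begin{cor}\label{cor:nodal}
Let $(x_j,r_j)$ be a flat blow-up sequence with $r_j$ dyadic and $r_j\le r(x_j)$, and let $v_i$ be as in Proposition \ref{prop:linear}. There are indices $i,k$ such that $P=(v_i-v_k)(\cdot,0)$ is not identically zero. Moreover, $P(y)=0$ whenever $y$ is the limit of a sequence $(y_j-x_j)/r_j$ with $y_j\in\MS$ and $r_j\le r(y_j)$.
\end{cor}

\begin{proof}
For such $y_j$, \eqref{eq:half} gives $I(y_j,sr_j)^2\le sI(y_j,r_j)^2$ for all dyadic $s\le1$. Hence the right side of \eqref{eq:expand} tends to zero as $s\to0$. In other words, $v_i(y,0)=c$ for every $i$.

This applies in particular to $y_j=x_j$. If all $v_i$ were equal, then by Proposition \ref{prop:linear}(a) all three terms in \eqref{eq:expand} would vanish for this sequence. But the left side equals $1$ at $s=1$. So $v_i\ne v_k$ for some $i$ and $k$. A caloric quadratic is determined by its values at $t=0$, and hence $P\not\equiv0$.
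\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangent}]
Propositions \ref{prop:smooth} and \ref{prop:orient} give everything except the last assertion. For that, we change the scales by bounded factors to make them dyadic and apply Corollary \ref{cor:nodal}. The nonzero caloric quadratic $v_i-v_k$ vanishes at $(0,0)$. At $t=-1$, it therefore has Gaussian mean zero and changes sign. Hence the $i$-th and $k$-th sheets cross within a fixed ball for all large $j$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

In this section, we combine the results above with a covering argument.

We begin by choosing the constants. Let $\mathcal Z$ be the family of sets $\{y\in L\mid P(y)=0\}$, where $L\subset\R^{n+1}$ is a hyperplane and $P$ is a nonzero polynomial of degree at most two on $L$. For $Z\in\mathcal Z$ and $\lambda\in(0,1)$, the set $Z\cap\overline B(0,1)$ can be covered by $C(n)\lambda^{1-n}$ balls of radius $\lambda$; see \cite{Won93}. Given $\ep>0$, we fix a dyadic $\lambda\in(0,1)$ such that
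\begin{equation}\label{eq:lambda}
C(n)(\lambda/4)^{1-n}\le\lambda^{1-n-\ep}.
\end{equation}

We say that a set $E\subset\MS$ is \emph{$(\delta,\bar r)$-uniform} if $\bar r\le\delta$, if $r(y)\ge\bar r$ for all $y\in E$, and if
\begin{equation*}
|\Theta(y,r)-\Theta(y',r')|\le\delta\qquad\text{for all }y,y'\in E\text{ and }r,r'\le\bar r.
\end{equation*}

\textbf{Step 1}: We show that there is $\delta>0$ with the following property. If $E$ is $(\delta,\bar r)$-uniform, $x\in E$ and $r\le\delta\bar r$ is dyadic, then $E\cap B(x,r)$ is covered by at most $\lambda^{1-n-\ep}$ balls of radius $\lambda r$ centered in $E$.

Suppose that this fails for $\delta_j\to0$, with sets $E_j$, points $x_j$ and scales $r_j$. Then $(x_j,r_j)$ is a blow-up sequence. After passing to a subsequence, it converges to a shrinker $\Sigma$. We may also assume that the closures of the sets
\begin{equation*}
\hat E_j=r_j^{-1}\big((E_j\cap B(x_j,r_j))-x_j\big)
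\end{equation*}
converge in the Hausdorff distance to a set $E_\infty\subset\overline B(0,1)$. We claim that $E_\infty$ is contained in a member of $\mathcal Z$.

\textbf{Case 1}: The sequence is flat. Then the claim is Corollary \ref{cor:nodal}.

\textbf{Case 2}: The sequence is not flat. Let $y\in E_\infty$ be the limit of $(y_j-x_j)/r_j$, where $y_j\in E_j$. By uniformity, $(y_j,r_j)$ is also a blow-up sequence. So $\Sigma$ satisfies both
\begin{equation*}
H=\tfrac12\la F,\nu\ra\qquad\text{and}\qquad H=\tfrac12\la F-y,\nu\ra.
\end{equation*}
Hence $y$ is orthogonal to every normal of $\Sigma$. If all normals were equal to $\pm e$, then $H=0$ and $\Sigma\subset e^\perp$, which is excluded. Thus the normals span a space of dimension at least two, and $E_\infty$ lies in a subspace of dimension $n-1$. Such a subspace belongs to $\mathcal Z$.

In both cases, \eqref{eq:lambda} shows that $E_\infty$ is covered by at most $\lambda^{1-n-\ep}$ balls of radius $\lambda/4$. For $j$ large, the concentric balls of radius $\lambda/2$ cover $\hat E_j$. We replace each one that meets $\hat E_j$ by a ball of radius $\lambda$ centered at a point of the intersection. This contradicts the choice of $E_j$.

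\textbf{Step 2}: Fix $\delta$ as in Step 1. For a dyadic $\bar r\le\min\{\delta,\sqrt T\}$ and an integer $l\ge0$, set
\begin{equation*}
E_{\bar r,l}:=\big\{y\in\MS\ \big|\ r(y)\ge\bar r,\ \ l\delta/2\le\Theta(y)\le\Theta(y,\bar r)\le(l+2)\delta/2\big\}.
\end{equation*}
These countably many sets are $(\delta,\bar r)$-uniform. They cover $\MS$, by Proposition \ref{prop:freq} and the convergence $\Theta(y,r)\to\Theta(y)$.

Let $E$ be one of these sets, and fix a dyadic $\rho\le\delta\bar r$. Since $E$ is bounded, it is covered by finitely many balls of radius $\rho$ centered in $E$. Applying Step 1 repeatedly, we cover $E$ by at most $C_E\lambda^{-m(n-1+\ep)}$ balls of radius $\lambda^m\rho$, for every $m\ge0$. Consequently,
\begin{equation*}
|B_r(E)|\le C_E\,r^{n+1}\,r^{-(n-1+\ep)}=C_E\,r^{2-\ep}\qquad\text{for all }r\in(0,1).
\end{equation*}
This is \eqref{eq:main}.

We have shown that $\MS$ is a countable union of sets of upper Minkowski dimension at most $n-1+\ep$. Its packing dimension, and hence its Hausdorff dimension, is therefore at most $n-1+\ep$; see \cite[Chapter 5]{Mat95}. Since $\ep>0$ is arbitrary, Theorem \ref{thm:main} follows. \qed

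\begin{thebibliography}{FHLS20}

\bibitem[And12]{And12} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.

\bibitem[Ang91]{Ang91} S. Angenent, \emph{On the formation of singularities in the curve shortening flow}, J. Differential Geom. 33 (1991), 601--633.

\bibitem[AV95]{AV95} S. Angenent and J. J. L. Vel\'azquez, \emph{Asymptotic shape of cusp singularities in curve shortening}, Duke Math. J. 77 (1995), 71--110.

\bibitem[CHN13]{CHN13} J. Cheeger, R. Haslhofer and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. 23 (2013), 828--847.

\bibitem[CM16]{CM16} T. H. Colding and W. P. Minicozzi II, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016), 443--471.

\bibitem[DHS26]{DHS26} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

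\bibitem[Eck04]{Eck04} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem[Eck13]{Eck13} K. Ecker, \emph{Partial regularity at the first singular time for hypersurfaces evolving by mean curvature}, Math. Ann. 356 (2013), 217--240.

\bibitem[EH91]{EH91} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991), 547--569.

\bibitem[ESS92]{ESS92} L. C. Evans, H. M. Soner and P. E. Souganidis, \emph{Phase transitions and generalized motion by mean curvature}, Comm. Pure Appl. Math. 45 (1992), 1097--1123.

\bibitem[FHW26]{FHW26} H. Fang, Y. Han and Z. Wang, \emph{Structure of singular sets for mean convex mean curvature flows}, arXiv:2612.28123.

\bibitem[FL25]{FL25} H. Fang and Y. Li, \emph{Volume estimates for the singular sets of mean curvature flows}, arXiv preprint, April 2025.

\bibitem[FHLS20]{FHLS20} J. Fischer, S. Hensel, T. Laux and T. Simon, \emph{The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions}, arXiv:2003.05478.

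\bibitem[HK17]{HK17} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017), 511--546.

\bibitem[Hea13]{Hea13} J. Head, \emph{On the mean curvature evolution of two-convex hypersurfaces}, J. Differential Geom. 94 (2013), 241--266.

\bibitem[Hui84]{Hui84} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984), 237--266.

\bibitem[Hui90]{Hui90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem[HS99a]{HS99a} G. Huisken and C. Sinestrari, \emph{Mean curvature flow singularities for mean convex surfaces}, Calc. Var. Partial Differential Equations 8 (1999), 1--14.

\bibitem[HS99b]{HS99b} G. Huisken and C. Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. 183 (1999), 45--70.

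\bibitem[Ish95]{Ish95} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995), 101--120.

\bibitem[LM24]{LM24} B. Lambert and E. M\"ader-Baumdicker, \emph{A note on Alexandrov immersed mean curvature flow}, J. Geom. Anal. 34 (2024).

\bibitem[Mat95]{Mat95} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[SW09]{SW09} W. Sheng and X.-J. Wang, \emph{Singularity profile in the mean curvature flow}, Methods Appl. Anal. 16 (2009), 139--155.

\bibitem[Sim83]{Sim83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.

\bibitem[SWX25]{SWX25} A. Sun, Z. Wang and J. Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, arXiv:2509.01707.

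\bibitem[Whi97]{Whi97} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.

\bibitem[Whi00]{Whi00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.

\bibitem[Whi03]{Whi03} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003), 123--138.

\bibitem[Won93]{Won93} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.

\end{thebibliography}

\end{document}
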